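# Finiteness of étale covers of proper rigid spaces in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a proper rigid-analytic space over an algebraically closed nonarchimedean field of characteristic $p$ has only finitely many finite étale covers of each degree. The space may be singular, and nothing is assumed about its reduction. Along the way, we show that Frobenius-preperiodic vector bundles of given rank and trivial determinant form a bounded family, even though no polarization is available. As applications, we obtain a finiteness theorem for covers tamely ramified along a normal crossings divisor, and a uniform bound for the Betti numbers of local systems of characteristic $p$.

## 1. Introduction

### 1.1. Main results

Let $C$ be an algebraically closed nonarchimedean field of characteristic $p>0$. Lang and Serre [LS57] proved that a normal projective variety over $C$ has finitely many étale covers of each degree. Grothendieck [SGA1, X, Th. 2.9] then showed that the étale fundamental group of a connected proper $C$-scheme is topologically finitely generated. It is now known to be finitely presented [ESS22, LSS24].

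Much less is known for proper rigid-analytic spaces. The algebraic arguments rest on hyperplane sections, and a proper rigid space need not contain any curve. Over $\mathbf C_p$, finite generation is expected for smooth proper spaces. Achinger–Hübner–Lara–Stix [AHLS26, §1] record this question, which they learned from Zavyalov. They prove, in every characteristic, that the *tame* fundamental group is finitely generated. This quotient discards the covers that are wildly ramified along the special fiber of a formal model.

Our main result is the analogue of the Lang–Serre theorem for the full fundamental group in characteristic $p$:

**Theorem 1.1.1** (Theorem 5.2.1). *Let $X$ be a connected proper rigid-analytic space over $C$. For every $n$, there are only finitely many isomorphism classes of finite étale covers of $X$ of degree $n$. Equivalently, $\pi_1^{\text{ét}}(X)$ has finitely many open subgroups of each index.*

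For tame covers, this follows from [AHLS26]. For covers with solvable Galois group, it follows from the finiteness of $\mathrm H^1(X',\mathbf F_\ell)$ for all primes $\ell$ and all finite étale $X'\to X$. The new case is that of wild covers with nonsolvable group. Their ramification along the special fiber has no evident bound. Even for cyclic covers it is not controlled by the degree and the special fiber, as ordinary elliptic curves with supersingular reduction show.

We do not prove finite generation, and our bound on the number of covers is ineffective. The proof uses the Frobenius of $X$, so it does not apply over $\mathbf C_p$.

Since Theorem 1.1.1 has no hypothesis on the reduction, it can be applied to fibrations in Tate curves. This lets us allow ramification along a divisor:

**Corollary 1.1.2** (Corollary 5.3.1). *Let $X$ be smooth, proper and connected, and let $D\subset X$ be a strict normal crossings divisor. Then $X\smallsetminus D$ has only finitely many finite étale covers of degree $n$ that are tame along $D$.*

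Our method also gives a bound that is uniform in the coefficient field:

**Corollary 1.1.3** (Corollary 5.3.2). *Let $X$ be proper and let $r\geq1$. There is a constant $B$ such that $\sum_j\dim_\kappa \mathrm H^j(X_{\text{ét}},\mathbf L)\le B$ for every finite field $\kappa$ of characteristic $p$ and every $\kappa$-local system $\mathbf L$ of rank $r$.*

### 1.2. Boundedness without a polarization

Write $F$ for the absolute Frobenius. We call a vector bundle $E$ *preperiodic* if the bundles $F^{e*}E$, $e\ge 0$, fall into finitely many isomorphism classes. As in the work of Lange–Stuhler [LSt77], étale covers give rise to such bundles. The heart of the paper is the following statement:

**Theorem 1.2.1** (Theorem 4.3.2). *Let $X$ be a proper rigid-analytic space over $C$ and let $r\ge1$. There are an affinoid space $S$ and an $S$-flat coherent sheaf $V$ on $X\times S$ such that every preperiodic vector bundle on $X$ of rank $r$ with trivial determinant is isomorphic to $V_s$ for some $s\in S(C)$.*

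For smooth projective varieties, this follows from the boundedness of semistable sheaves [Lan04]. In general neither $X$ nor the special fiber of any formal model has an ample line bundle; Hopf surfaces are the standard example (cf. [Li20]). So there is no Hilbert polynomial to fix.

We use instead a model $\mathfrak X$ whose special fiber $Y$ has projective irreducible components. The argument has three steps.

1. The trace of Frobenius presents a twist of $E$ as a quotient of a high Frobenius pushforward. This gives a formal model of the twist whose reduction is generated in bounded degree on each thickened component of $Y$. Here we adapt the regularity argument of Keeler [Kee08] and Schwede [Sch14].
2. If $\mathcal N\subset\mathcal E$ are two models of one sheaf, their reductions have filtrations with the same graded pieces in opposite orders. We prove this by elementary modifications in the style of Langton [Lgt75].
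3. The first graded piece is both a quotient of the reduction of $\mathcal N$ and a subsheaf of the reduction of $\mathcal E$. It is thus constrained from both sides, and so it is bounded. We remove it and repeat. The process stops after boundedly many steps by noetherianity.

The determinant supplies a suitable $\mathcal E$. Theorem 1.1.1 then follows because bundles fixed by Frobenius are infinitesimally rigid as Frobenius modules.

### Organization of the paper

Section 2 treats sheaves on the special fiber. Section 3 compares formal models of a sheaf and proves our boundedness criterion. We prove Theorem 1.2.1 in Section 4, and Theorem 1.1.1 and the two corollaries in Section 5.

### Notation and conventions

The field $C$ is complete for a nontrivial valuation of rank $1$. We write $\mathcal O_C$, $\mathfrak m$ and $k$ for its valuation ring, maximal ideal and residue field, and we fix a nonzero $\varpi\in\mathfrak m$. Points of rigid spaces are $C$-points.

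A *model* of a proper rigid space $X$ is an admissible formal $\mathcal O_C$-scheme $\mathfrak X$ with generic fiber $X$. Its special fiber $\mathfrak X_k$ is proper [Tem00]. A *lattice* on $\mathfrak X$ is a coherent module $\mathcal N$ without $\varpi$-torsion. Its reduction is $\mathcal N_k=\mathcal N/\mathfrak m\mathcal N$.

We use the following facts from [BL93] and [Bos14, §§7–8]. The coordinate rings of $\mathfrak X$ are coherent. A finitely generated module without $\varpi$-torsion over such a ring is finitely presented. Every coherent sheaf on $X$ is the generic fiber of a lattice. In particular, the saturation of a sublattice $\mathcal N\subset\mathcal E$ with respect to $\varpi$ is a lattice, and its reduction injects into $\mathcal E_k$.

Since $\mathcal O_C$ is perfect, $F$ is finite on $X$, $\mathfrak X$ and $\mathfrak X_k$. For a lattice $\mathcal N$, the sheaf $F_*\mathcal N$ is a lattice with reduction $F_*(\mathcal N_k)$.

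## 2. Bounded families on the special fiber

This section contains the purely algebraic part of the argument. We let $Y$ be a proper $k$-scheme.

### 2.1. Ultraproducts

A family $(\mathcal F_i)_{i\in I}$ of coherent sheaves on $Y$ is *bounded* if there are a $k$-scheme $T$ of finite type and a coherent sheaf on $Y\times T$ having each $\mathcal F_i$ as a fiber over some $k$-point. Following van den Dries–Schmidt [vdDS84], we test boundedness with ultraproducts.

Fix an ultrafilter on $I$. "Almost all $i$" means all $i$ in some member of the ultrafilter. Let $k^*$ be the ultrapower of $k$, which is an algebraically closed field, and put $Y^*=Y\otimes_kk^*$.

A coherent sheaf $\mathcal F^*$ on $Y^*$ descends to $Y\otimes_k R$ for a finitely generated subalgebra $R\subset k^*$. This inclusion is represented by homomorphisms $R\to k$, defined for almost all $i$. Base change along them gives the *specializations* of $\mathcal F^*$.

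We call $(\mathcal F_i)$ *almost bounded* if it agrees, for almost all $i$, with the specializations of some $\mathcal F^*$. Equivalently, the family is bounded on some member of the ultrafilter.

**Lemma 2.1.1.**

1. *Specialization is exact and faithful. It commutes with tensor products, with $\mathcal Tor_1$, and with pullback and pushforward along a fixed finite morphism.*
2. *Kernels, images and cokernels of arbitrary families of maps between almost bounded families are almost bounded. So are extensions of almost bounded families.*
3. *Let $\mathcal J_i^0\subset\mathcal J_i^1\subset\cdots\subset\mathcal H_i$ be subsheaves. Suppose that $(\mathcal H_i)$ and each $(\mathcal J^j_i)_i$ are almost bounded. Then there is a $j$ with $\mathcal J_i^j=\mathcal J_i^{j+1}$ for almost all $i$.*
4. *A family that is almost bounded for every ultrafilter on $I$ is bounded.*

*Proof.* A nonzero element of $R$ has nonzero image in $k$ for almost all $i$. So we may localize $R$ at will, and (1) follows from generic flatness.

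For the same reason, we may assume that $\operatorname{Hom}$ and $\operatorname{Ext}^1$ between two given sheaves on $Y\otimes R$ are finite free $R$-modules that commute with base change. Hence $\operatorname{Ext}^j(\mathcal F^*,\mathcal G^*)$ is the ultraproduct of the spaces $\operatorname{Ext}^j(\mathcal F_i,\mathcal G_i)$ for $j=0,1$. Thus every family of maps or extensions comes from $Y^*$. This gives (2). It also gives (3), since $Y^*$ is noetherian.

If a family is unbounded, the subsets of $I$ on which it is bounded form a proper ideal. Some ultrafilter contains none of them, which proves (4). $\square$

In particular, for an almost bounded family, $h^0(\mathcal F_i)$ is constant for almost all $i$. If $Y$ is projective, then one twist makes almost all $\mathcal F_i$ globally generated.

### 2.2. Bounded generation

From now on we assume that $Y$ has *projective components*, meaning that its reduced irreducible components are projective. For a component $Z$ with ideal $\mathcal I$, we put $Z_n=V(\mathcal I^n)$.

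**Lemma 2.2.1.** *If $\mathcal A$ is ample on $Z$, then some positive power of $\mathcal A$ extends to a very ample line bundle on $Z_n$.*

*Proof.* For large $a$, the map $F^a\colon Z_n\to Z_n$ factors through a finite map $Z_n\to Z$. The pullback of $\mathcal A$ along it is ample and restricts to $\mathcal A^{p^a}$ on $Z$. $\square$

**Definition 2.2.2.** A family $(\mathcal F_i)$ is *boundedly generated* if, for each component $Z$ and each $n\ge1$, there is a line bundle $\mathcal B$ on $Z_n$ such that $\mathcal F_i|_{Z_n}\otimes\mathcal B$ is globally generated for almost all $i$.

The number of generators is not required to be bounded. Almost bounded families are boundedly generated. Bounded generation passes to quotients, tensor products and exterior powers. It also passes to certain kernels:

**Lemma 2.2.3.** *Let $0\to\mathcal T_i\to\mathcal F_i\to\mathcal J_i\to0$ be exact sequences. If $(\mathcal F_i)$ is boundedly generated and $(\mathcal J_i)$ is almost bounded, then $(\mathcal T_i)$ is boundedly generated.*

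*Proof.* Fix $Z$ and $n$. By Artin–Rees on $Y^*$, there is an $n'\ge n$ such that
$$\mathcal Tor_1(\mathcal J_i,\mathcal O_{Z_{n'}})\longrightarrow\mathcal Tor_1(\mathcal J_i,\mathcal O_{Z_n})$$
is zero for almost all $i$. Put $Z'=Z_{n'}$ and $\mathcal K_i=\ker(\mathcal F_i|_{Z'}\to\mathcal J_i|_{Z'})$. Then $\mathcal K_i$ is the cokernel of $\mathcal Tor_1(\mathcal J_i,\mathcal O_{Z'})\to\mathcal T_i|_{Z'}$. By the choice of $n'$, the surjection $\mathcal T_i|_{Z'}\to\mathcal T_i|_{Z_n}$ factors through $\mathcal K_i$. It therefore suffices to find one twist that makes almost all $\mathcal K_i$ globally generated.

Choose $\mathcal B$ on $Z'$ as in Definition 2.2.2, and let $W_i=\mathrm H^0(\mathcal F_i|_{Z'}\otimes\mathcal B)$. Write $W_i=W_i'\oplus W_i''$, where $W_i'$ is the kernel of $W_i\to \mathrm H^0(\mathcal J_i|_{Z'}\otimes\mathcal B)$. The dimension of $W''_i$ is bounded for almost all $i$. Hence the sheaves
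$$\mathcal R_i=\ker\bigl(W_i''\otimes\mathcal B^{-1}\to\mathcal J_i|_{Z'}\bigr)$$
are almost bounded. Now $\mathcal K_i$ is a quotient of $(W'_i\otimes\mathcal B^{-1})\oplus\mathcal R_i$, and $Z'$ is projective by Lemma 2.2.1. So a fixed sufficiently ample twist works. $\square$

**Lemma 2.2.4.** *Let $\mathcal G_i\subset\mathcal H_i$. If $(\mathcal G_i)$ is boundedly generated and $(\mathcal H_i)$ is almost bounded, then $(\mathcal G_i)$ is almost bounded.*

*Proof.* Some product $\mathcal I_1\cdots\mathcal I_t$ of ideals of components, with repetitions allowed, kills all $\mathcal H_i$. We induct on $t$, the case $t=0$ being trivial.

Let $Z=V(\mathcal I_t)$, and let $\mathcal J_i$ be the image of $\mathcal G_i$ in $\mathcal H_i|_Z$. By bounded generation, for a fixed $\mathcal B$ and almost all $i$, the sheaf $\mathcal J_i$ is the image of $W_i\otimes\mathcal B^{-1}\to\mathcal H_i|_Z$ for a subspace $W_i\subset \mathrm H^0(\mathcal H_i|_Z\otimes\mathcal B)$. These subspaces have bounded dimension, so $(\mathcal J_i)$ is almost bounded.

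The kernels $\mathcal G_i\cap\mathcal I_t\mathcal H_i$ are boundedly generated by Lemma 2.2.3. They are almost bounded by induction, applied to $\mathcal I_t\mathcal H_i$. We conclude by Lemma 2.1.1(2). $\square$

**Definition 2.2.5.** Two coherent sheaves $\mathcal F$ and $\mathcal G$ have *opposite filtrations* if there are finite filtrations
$$\mathcal F=\mathcal T^0\supset\mathcal T^1\supset\dots\supset\mathcal T^n=0,\qquad 0=\mathcal J^0\subset\mathcal J^1\subset\dots\subset\mathcal J^n=\mathcal G$$
with $\mathcal T^{j}/\mathcal T^{j+1}\cong\mathcal J^{j+1}/\mathcal J^{j}$ for all $j$.

**Proposition 2.2.6.** *Suppose that $\mathcal F_i$ and $\mathcal G_i$ have opposite filtrations for each $i$, of arbitrary lengths $n_i$. Suppose that $(\mathcal F_i)$ is boundedly generated and that $\mathcal G_i\subset\mathcal H_i$ with $(\mathcal H_i)$ almost bounded. Then $(\mathcal F_i)$ is almost bounded.*

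*Proof.* We may assume that all graded pieces are nonzero. Put $\mathcal T^j_i=0$ and $\mathcal J_i^j=\mathcal G_i$ for $j>n_i$.

We claim that, for each fixed $j$, the family $(\mathcal T^j_i)$ is boundedly generated and $(\mathcal J^j_i)$ is almost bounded. This holds for $j=0$. Assume it for $j$. The sheaf $\mathcal J_i^{j+1}/\mathcal J_i^j$ is a quotient of $\mathcal T_i^j$ and a subsheaf of $\mathcal H_i/\mathcal J_i^j$. By Lemma 2.2.4, these sheaves are almost bounded. So $(\mathcal J_i^{j+1})$ is almost bounded, and $(\mathcal T_i^{j+1})$ is boundedly generated by Lemma 2.2.3. This proves the claim.

By Lemma 2.1.1(3), there is a $j$ with $n_i\le j$ for almost all $i$. Thus $(\mathcal F_i)$ is an extension of $j$ almost bounded families. $\square$

### 2.3. Frobenius pushforwards

Our source of boundedly generated families is the following variant of the regularity arguments in [Kee08, Sch14].

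**Proposition 2.3.1.** *One can attach an integer $e(\mathcal N)$ to each coherent sheaf $\mathcal N$ on $Y$ so that the following holds. For each component $Z$ and each $n\geq 1$, a single line bundle on $Z_n$ makes $(F^e_*\mathcal N)|_{Z_n}$ globally generated after twisting, for all $\mathcal N$ and all $e\ge e(\mathcal N)$.*

*Proof.* There are finitely many components, so we may fix $Z$, with ideal $\mathcal I$. Choose $g\geq1$ such that $\mathcal I$ is locally generated by $g$ elements. Choose an ample $\mathcal A$ on $Z$ such that $\mathcal I/\mathcal I^2\otimes\mathcal A$ is generated by global sections, say $N$ of them.

Put $\operatorname{gr}^s=\mathcal I^s\mathcal N/\mathcal I^{s+1}\mathcal N$. Then $\bigoplus_s\operatorname{gr}^s\otimes\mathcal A^s$ is a coherent sheaf on $Z\times\mathbf A^N$. Serre vanishing over $\mathbf A^N$ gives a constant $c$, depending on $\mathcal N$, with
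$$\mathrm H^j(Z,\operatorname{gr}^s\otimes\mathcal A^{s+t})=0\qquad(j>0,\ s\ge0,\ t\ge c).\tag{2.3.2}$$
We require $q=p^e\ge c$. This condition does not involve $n$.

Now fix $n$, and put $\mathcal N'=\mathcal N/\mathcal I^{gnq}\mathcal N$. The sheaf $F^e_*\mathcal N'$ lives on $Z_{gn}$. Since $\mathcal I^{gq}\subset\mathcal I^{[q]}$, it surjects onto
$$(F^e_*\mathcal N)|_{Z_n}=F^e_*\bigl(\mathcal N/(\mathcal I^{[q]})^n\mathcal N\bigr).$$
It has a filtration with graded pieces $F^e_*\operatorname{gr}^s$ for $s<gnq$.

By Lemma 2.2.1, choose a very ample $\mathcal B$ on $Z_{gn}$ with $\mathcal B|_Z=\mathcal A^u$ and $u\ge1$. For $j>0$ and $m\ge gn+1$, the projection formula and (2.3.2) give
$$\mathrm H^j(F_*^e\operatorname{gr}^s\otimes\mathcal B^m)=\mathrm H^j(Z,\operatorname{gr}^s\otimes\mathcal A^{uqm})=0,$$
because $uqm-s\ge q\ge c$. By Castelnuovo–Mumford regularity, $F^e_*\mathcal N'\otimes\mathcal B^{gn+1+\dim Z}$ is globally generated. This twist is independent of $\mathcal N$ and $e$. $\square$

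## 3. Lattices

In this section, we turn Proposition 2.2.6 into a boundedness criterion for lattices.

### 3.1. Choice of a model

**Lemma 3.1.1.** *Every proper rigid space has a model whose special fiber has projective components.*

*Proof.* Fix a model $\mathfrak X$. Call a closed subset $W\subset\mathfrak X_k$ *good* if there is an admissible blow-up $\mathfrak X'\to\mathfrak X$ such that every integral closed subscheme of $\mathfrak X'_k$ lying over $W$ is projective. Any admissible blow-up dominating $\mathfrak X'$ then has the same property, because its special fiber is projective over $\mathfrak X'_k$. So finite unions of good subsets are good. By noetherian induction, it suffices to treat an integral $W$ whose proper closed subsets are good.

By Chow's lemma in its blow-up form [RG71, I, Cor. 5.7.14], there is a nonzero ideal $\mathcal I\subset\mathcal O_W$ with $\operatorname{Bl}_{\mathcal I}W$ projective. The scheme $\mathfrak X_k$ is the limit of the schemes $\mathfrak X\otimes\mathcal O_C/a$ for $0\neq a\in\mathfrak m$. Hence there is an open ideal $\mathcal J\subset\mathcal O_{\mathfrak X}$ of finite type with $\mathcal J\mathcal O_W=\mathcal I$.

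The special fiber of $\operatorname{Bl}_{\mathcal J}\mathfrak X$ contains $\operatorname{Bl}_{\mathcal I}W$ as a closed subscheme. Each integral closed subscheme over $W$ either lies in $\operatorname{Bl}_{\mathcal I}W$ or lies over the good subset $V(\mathcal I)$. Passing to a common blow-up shows that $W$ is good. $\square$

**Lemma 3.1.2.** *Let $\mathfrak X$ be as in Lemma 3.1.1, and let $Z\to X$ be finite, with $Z$ reduced of pure dimension $d$. Then $Z$ has a model that is finite over $\mathfrak X$ and whose special fiber is reduced, of pure dimension $d$, and has projective components.*

*Proof.* Take the power-bounded functions on the preimages of the affine opens of $\mathfrak X$. Since $C$ is algebraically closed, the Grauert–Remmert theorem [BGR84, §6.4] shows that they define a finite model with reduced special fiber. Every nonempty affine open of this fiber has the same dimension $d$ as its generic fiber. Each component is finite over a projective scheme, hence projective. $\square$

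### 3.2. Comparing two lattices

The valuation of $C$ is not discrete, so the size of an elementary modification has to be chosen with care. The next lemma provides it.

**Lemma 3.2.1.** *Let $\mathcal Q\ne0$ be a coherent module on a model $\mathfrak X$, killed by a power of $\varpi$. There is a nonzero $a\in\mathfrak m$ such that $\mathcal Q/a\mathcal Q$ is flat over $\mathcal O_C/a$ and the map $\mathcal Q[a]\to\mathcal Q_k$ is nonzero.*

*Proof.* It suffices to find such an element on each member of a finite affine cover on which $\mathcal Q\neq0$, and then to take one of largest absolute value. So consider a nonzero module $Q$ on an affine open, with $\varpi^NQ=0$.

Put $\Lambda=\mathcal O_C/\varpi^{N+1}$. Then $Q$ is finitely presented over a polynomial ring over $\Lambda$. So $Q=Q_0\otimes_{\Lambda_0}\Lambda$, where $\Lambda_0$ is a finitely generated subring of $\Lambda$, localized at the contraction of the maximal ideal. The ring $\Lambda_0$ is noetherian and its maximal ideal is nil, so it is Artinian.

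Choose a surjection onto $Q_0$ from a free $\Lambda_0$-module, possibly of infinite rank, that is bijective modulo the maximal ideal. The coordinates of the elements of its kernel generate a proper, finitely generated ideal of $\Lambda_0$. The extension of this ideal to $\Lambda$ is generated by some $a\in\mathfrak m$.

After base change, $Q=P/R$ with $P$ free over $\Lambda$ and $R\subset aP$. The element $a$ is nonzero in $\Lambda$, because $Q$ is not free. Moreover, $R$ contains an element $ax$ such that $x\in P$ has a unit coordinate. Thus $Q/aQ=P/aP$ is free, and $x$ defines an element of $Q[a]\smallsetminus\mathfrak mQ$. $\square$

**Proposition 3.2.2.** *Let $\mathcal N\subset\mathcal E$ be lattices with the same generic fiber. Then $\mathcal N_k$ and $\mathcal E_k$ have opposite filtrations in which $\mathcal T^1$ and $\mathcal J^1$ are the kernel and the image of $\mathcal N_k\to\mathcal E_k$.*

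*Proof.* Write $\mathcal T$ and $\mathcal J$ for this kernel and image. We may assume that $\mathcal Q=\mathcal E/\mathcal N$ is nonzero. Choose $a$ as in Lemma 3.2.1, and put
$$\mathcal N'=\{x\in\mathcal E: ax\in\mathcal N\}.$$
Let $\mathcal T'$ and $\mathcal J'$ be the kernel and image of $\mathcal N'_k\to\mathcal E_k$. Since $\mathcal Q[a]\to\mathcal Q_k=\mathcal E_k/\mathcal J$ is nonzero, we have $\mathcal J\subsetneq\mathcal J'$.

*Step 1. There is an exact sequence $0\to\mathcal J\to\mathcal N'_k\to\mathcal T\to0$, where $\mathcal J\to\mathcal N'_k\to\mathcal E_k$ is the inclusion.*

The kernel of $\mathcal E/a\to\mathcal Q/a$ is $\mathcal N/a\mathcal N'$. Since $\mathcal Q/a$ is flat over $\mathcal O_C/a$, we get
$$\mathcal N\cap c\,\mathcal E=c\,\mathcal N+a\,\mathcal N'\quad\text{for every }c\in\mathcal O_C\text{ dividing }a.\tag{3.2.3}$$
In particular, $\mathcal N\cap\mathfrak m\mathcal E=\mathfrak m\mathcal N+a\mathcal N'$.

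Let $\iota\colon\mathcal N_k\to\mathcal N'_k$ be induced by the inclusion, and let $\beta\colon\mathcal N'_k\to\mathcal N_k$ be induced by multiplication by $a$. The last equality says that $\operatorname{im}\beta=\mathcal T$. Since $\iota\beta=0$, the map $\iota$ factors through $\mathcal J$. The induced map $\mathcal J\to\mathcal N'_k$ is injective, as one sees by composing with $\mathcal N'_k\to\mathcal E_k$.

Clearly $\beta\iota=0$. Conversely, suppose that $ax=by$ with $x\in\mathcal N'$, $y\in\mathcal N$ and $b\in\mathfrak m$. We may enlarge $|b|$ so that $a=bc$ with $c\in\mathcal O_C$. Then $y=cx$ lies in $c\mathcal N+bc\mathcal N'$ by (3.2.3). Hence $x\in\mathcal N+b\mathcal N'$. This proves $\ker\beta=\operatorname{im}\iota$.

*Step 2. End of proof.*

Step 1 gives an exact sequence
$$0\to\mathcal T'\to\mathcal T\to\mathcal J'/\mathcal J\to0.$$
Repeat the construction with $\mathcal N'$ in place of $\mathcal N$. The images in $\mathcal E_k$ increase strictly, so we reach $\mathcal E$ after finitely many steps. The successive kernels and images form the required filtrations. $\square$

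**Corollary 3.2.4.** *Assume that $\mathfrak X_k$ has projective components. Let $\mathcal N_i\hookrightarrow\mathcal E_i$ be injections of lattices. If $(\mathcal N_{i,k})$ is boundedly generated and the $\mathcal E_{i,k}$ embed into an almost bounded family, then $(\mathcal N_{i,k})$ is almost bounded.*

*Proof.* Replace $\mathcal E_i$ by the saturation of $\mathcal N_i$. Then apply Propositions 3.2.2 and 2.2.6. $\square$

### 3.3. A criterion in terms of the determinant

We now construct the lattices $\mathcal E_i$ from information on the generic fiber.

**Theorem 3.3.1.** *Let $X$ be normal, connected and proper. Let $\mathfrak X$ be a model whose special fiber $Y$ is reduced and has projective components. Let $\mathcal N_i$ be lattices whose generic fibers $N_i$ are torsion-free of rank $\rho\ge1$. Assume that:*

1. *the family $(\mathcal N_{i,k})$ is boundedly generated;*
2. *all the sheaves $(\bigwedge^\rho N_i)/\mathrm{torsion}$ embed into one coherent sheaf $D$ on $X$.*

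*Then $(\mathcal N_{i,k})$ is almost bounded.*

*Proof.* Let $d=\dim X$, so that $Y$ has pure dimension $d$. Let $\mu\colon\widetilde Y\to Y$ be the normalization, and let $\mathcal A$ be an ample line bundle on the projective scheme $\widetilde Y$. All statements below are meant for almost all $i$.

Since $Y$ is reduced, the reduction of any lattice is free near the generic points of $Y$. By flatness and Nakayama's lemma, the lattice itself is free there, and its rank equals the generic rank on $X$.

*Step 1. The determinants are almost bounded.*

Let $\mathcal D_i$ be the image of $\bigwedge^\rho\mathcal N_i$ in $D$. After rescaling the embeddings, all $\mathcal D_i$ lie in one lattice of $D$. The family $(\mathcal D_{i,k})$ is boundedly generated by (1). So it is almost bounded by Corollary 3.2.4. Let $\mathcal D^*$ be the corresponding sheaf on $Y^*$.

*Step 2. Let $\mathcal D'_i$ be the saturation of $\mathcal D_i$ in its double dual. Then the $\mathcal D'_{i,k}$ embed into $\mu_*\mathcal A^m$ for a fixed $m$.*

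Locally, $\mathcal D'_i$ is a saturated sublattice of a free module. So $\mathcal D'_{i,k}$ embeds into the product of its generic stalks. The map $\mathcal D_{i,k}\to\mathcal D'_{i,k}$ is bijective at the generic points. Hence its kernel $\mathcal T_i$ is the largest subsheaf of $\mathcal D_{i,k}$ supported in dimension $<d$. Let $\mathcal J_i$ be its image.

For large $m_1$, there is a map $\mathcal D^*\to\mu_*\mathcal A^{m_1}$ on $Y^*$ that is bijective at the generic points. Its specializations $\alpha_i$ have kernel $\mathcal T_i$. Thus the $\mathcal T_i$ are the specializations of a sheaf $\mathcal T^*$ supported in dimension $<d$.

On each member of a finite affine cover, $\mathcal T^*$ has a finite filtration whose quotients are structure sheaves of integral subschemes of dimension $<d$. These subschemes stay integral under specialization [EGA, IV 9.7.7]. So there is an $\ell$ that bounds the length of $\mathcal T_i$ at every point of codimension $1$ of $Y$.

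Let $\mathcal K^*$ be the annihilator of $\mathcal T^*$, with specializations $\mathcal K_i$. By Proposition 3.2.2, the sheaves $\mathcal D'_{i,k}/\mathcal J_i$ and $\mathcal T_i$ have filtrations with the same graded pieces. Each piece is killed by $\mathcal K_i$, and at most $\ell$ pieces are nonzero at a given point of codimension $1$. Therefore $\mathcal K_i^\ell$ kills $\mathcal D'_{i,k}/\mathcal J_i$ at every such point.

For large $m_2$, choose a section of $(\mathcal K^*)^\ell\cdot\mathcal A^{m_2}$ on $\widetilde Y^*$ that is nonzero on every component. Let $h_i$ be its specializations. The map $\alpha_i$ extends to an embedding of $\mathcal D'_{i,k}$ into the sheaf of rational sections of $\mathcal A^{m_1}$. By the previous paragraph, $h_i\alpha_i(x)$ has no pole in codimension $1$ on $\widetilde Y$, for any local section $x$ of $\mathcal D'_{i,k}$. As $\widetilde Y$ is normal, $h_i\alpha_i$ embeds $\mathcal D'_{i,k}$ into $\mu_*\mathcal A^{m_1+m_2}$.

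*Step 3. End of proof.*

Put $\mathcal P_i=\bigwedge^{\rho-1}\mathcal N_i$ and $\mathcal E_i=\mathcal Hom(\mathcal P_i,\mathcal D'_i)$. The wedge product gives a map of lattices $\mathcal N_i\to\mathcal E_i$. It is injective because $N_i$ is torsion-free.

A local presentation of $\mathcal P_i$ exhibits $\mathcal E_i$ as a saturated sublattice of a sum of copies of $\mathcal D'_i$. Together with Step 2, this gives injections
$$\mathcal E_{i,k}\hookrightarrow\mathcal Hom(\mathcal P_{i,k},\mathcal D'_{i,k})\hookrightarrow\mu_*\mathcal Hom(\mu^*\mathcal P_{i,k},\mathcal A^m).$$
By (1), the sheaf $\mu^*\mathcal P_{i,k}\otimes\mathcal A^{m'}$ is globally generated for a fixed $m'$. It has generic rank $\rho$, so $\rho$ suitable sections span it at all generic points. Evaluation on these sections embeds $\mathcal E_{i,k}$ into the fixed sheaf $(\mu_*\mathcal A^{m+m'})^{\oplus\rho}$. We conclude by Corollary 3.2.4. $\square$

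## 4. Boundedness of preperiodic bundles

The goal of this section is Theorem 1.2.1. We let $X$ be any proper rigid space, and we fix a model $\mathfrak X$ as in Lemma 3.1.1.

### 4.1. The trace of Frobenius

On a singular space, the trace $F_*\omega\to\omega$ need not be surjective. The next two lemmas let us work with its stable image instead.

**Lemma 4.1.1.** *Let $Z$ be a normal, connected, proper rigid space. There is a torsion-free coherent sheaf $M_Z$ of rank $1$ with a surjection $F_*M_Z\to M_Z$.*

*Proof.* Let $d=\dim Z$, and let $\omega$ be the reflexive hull of $\Omega^d_Z$. For an affinoid open $\operatorname{Sp}A\subset Z$, the ring $A$ is normal and $F$-finite. On the regular locus of $\operatorname{Spec}A$, the Cartier operator is a canonical surjection $F_*\Omega^d\to\Omega^d$. The complement has codimension at least $2$, so the operator extends uniquely to $\omega$. These extensions glue to a map $F_*\omega\to\omega$.

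For a coherent module $\omega$ with such a map over a noetherian $F$-finite ring, the images of the iterates $F^e_*\omega\to\omega$ stabilize ([Gab04, Lem. 13.1], [BB11, Prop. 2.14]). Let $M_Z$ be the stable image. It agrees with $\omega$ on the smooth locus, so it has rank $1$. $\square$

We call a coherent sheaf on $X$ *elementary* if it has the form $\nu_*G$, where:

- $\nu\colon Z\to X$ is finite, with $Z$ normal and connected;
- $G$ is a nonzero torsion-free quotient of $M_Z\otimes G'$ for some coherent sheaf $G'$ on $Z$.

**Lemma 4.1.2.** *Every coherent sheaf on $X$ has a finite filtration with elementary quotients.*

*Proof.* Coherent subsheaves of a coherent sheaf satisfy the ascending chain condition. So it suffices to find an elementary subsheaf of a given $H\ne0$.

Choose a coherent ideal $I$ that is maximal with $H[I]\ne0$. If $I_1,I_2\supsetneq I$, then $H[I_1]=H[I_2]=0$, so $I_1I_2\not\subset I$. Hence $W=V(I)$ is reduced and irreducible. By maximality again, $H[I]$ is torsion-free on $W$.

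Let $\nu\colon Z\to W$ be the normalization, which is finite with $Z$ connected [Con99, §2]. Write $\mathcal Hom_{\mathcal O_W}(\nu_*\mathcal O_Z,H[I])=\nu_*G_0$. Then $G_0$ is torsion-free. Evaluation at $1$ gives a map $\nu_*G_0\to H[I]$ that is generically bijective, hence injective. Take for $G$ the image of the generically surjective map
$$M_Z\otimes\mathcal Hom(M_Z,G_0)\to G_0.\qquad\square$$

### 4.2. Bounded reduction

**Definition 4.2.1.** A family of coherent sheaves on $X$ has *bounded reduction* if its members admit lattices on $\mathfrak X$ whose reductions form a bounded family.

**Lemma 4.2.2.** *Families with bounded reduction are stable under extensions.*

*Proof.* Let $0\to N'\to N\to N''\to0$ be exact, and let $\mathcal N'$, $\mathcal N''$ be lattices in the outer terms. Choose a lattice in $N$ whose image contains $\mathcal N''$, and let $\mathcal P$ be the preimage of $\mathcal N''$ in it. For large $a$, we have $\mathcal P\cap N'\subset\varpi^{-a}\mathcal N'$. Then $\mathcal P+\varpi^{-a}\mathcal N'$ is an extension of $\mathcal N''$ by a lattice isomorphic to $\mathcal N'$. Its reduction is an extension of $\mathcal N''_k$ by $\mathcal N'_k$. Now apply parts (2) and (4) of Lemma 2.1.1. $\square$

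**Proposition 4.2.3.** *The preperiodic vector bundles on $X$ of rank $r$ with trivial determinant have bounded reduction.*

*Proof.* Let $(E_i)$ be the family of these bundles.

*Step 1. Reduction to a normal space.*

Apply Lemma 4.1.2 to $\mathcal O_X$. By Lemma 4.2.2, it suffices to treat the family $E_i\otimes\nu_*G=\nu_*(\nu^*E_i\otimes G)$ for one elementary sheaf $\nu_*G$.

Take the model of $Z$ given by Lemma 3.1.2. Finite pushforward preserves lattices and boundedness, and it commutes with reduction. The bundles $\nu^*E_i$ are preperiodic with trivial determinant. So we may assume that $X$ and $\mathfrak X$ are as in Theorem 3.3.1. We must show that the sheaves $N_i=E_i\otimes G$ have bounded reduction, where $G$ is a torsion-free quotient of $M_X\otimes G'$.

*Step 2. Construction of the lattices.*

Fix a lattice $\mathcal G'$ in $G'$. For each $i$, there is a bundle $E_i'$ with $F^{e*}E_i\cong E'_i$ for infinitely many $e$. Choose any lattice $\mathcal P_i$ in $E'_i\otimes M_X$. Then choose such an exponent $e_i$ with $e_i\ge e(\mathcal P_{i,k})$, in the notation of Proposition 2.3.1.

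The projection formula and Lemma 4.1.1 give a surjection
$$F^{e_i}_*(E_i'\otimes M_X)\otimes G'\cong E_i\otimes F^{e_i}_*M_X\otimes G'\twoheadrightarrow E_i\otimes M_X\otimes G'\twoheadrightarrow N_i.$$
Let $\mathcal N_i\subset N_i$ be the image of $F_*^{e_i}\mathcal P_i\otimes\mathcal G'$. It is a lattice, and $\mathcal N_{i,k}$ is a quotient of $F_*^{e_i}(\mathcal P_{i,k})\otimes\mathcal G'_k$. By Proposition 2.3.1, the family $(\mathcal N_{i,k})$ is boundedly generated for every ultrafilter.

*Step 3. The determinants.*

Let $g$ be the rank of $G$. Put $\rho=rg$ and $D=\bigl(\bigwedge^\rho G^{\oplus r}\bigr)/\mathrm{torsion}$. A local section $\gamma$ of $\mathrm{GL}_r(\mathcal O_X)$ acts on $D$ by $\det(\gamma)^g$. Indeed, this holds where $G$ is locally free, and $D$ is torsion-free.

The transition matrices of $E_i$ can be chosen in $\mathrm{SL}_r$. Hence $(\bigwedge^\rho N_i)/\mathrm{torsion}\cong D$ for all $i$. Theorem 3.3.1 and Lemma 2.1.1(4) now show that $(\mathcal N_{i,k})$ is bounded. $\square$

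### 4.3. Analytic families

It remains to pass from the special fiber to an affinoid parameter space.

**Proposition 4.3.1.** *Let $(N_i)$ have bounded reduction. There are an affinoid $S$ and an $S$-flat coherent sheaf $V$ on $X\times S$ that has every $N_i$ as a fiber.*

*Proof.* Let $\mathcal N_i$ be lattices with bounded reductions. Let $\mathcal C_n$ be the stack over $\mathcal O_C/\varpi^n$ of flat families of finitely presented sheaves on $\mathfrak X\otimes\mathcal O_C/\varpi^n$. It is algebraic and locally of finite presentation ([Lie06, Th. 2.1], [SP, Tag 08WC]). We have $\mathcal C_{n+1}\otimes\mathcal O_C/\varpi^n=\mathcal C_n$.

By generic flatness, the points $[\mathcal N_{i,k}]$ lie in a quasi-compact open of $\mathcal C_1$. Choose a smooth map $\operatorname{Spec}B_1\to\mathcal C_1$ whose image contains them. A smooth map from an affine scheme to an algebraic stack lifts along any first order thickening of the stack [SP, Tag 0CKI]. We thus obtain compatible smooth maps $\operatorname{Spec}B_n\to\mathcal C_n$ with $B_{n+1}/\varpi^n=B_n$.

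Let $B$ be the quotient of $\varprojlim B_n$ by its $\varpi$-power torsion. It is an admissible $\mathcal O_C$-algebra. The universal sheaves give a compatible system of $B/\varpi^n$-flat sheaves. Their limit is a lattice $\mathcal V$ on $\mathfrak X\times\operatorname{Spf}B$. It is $B$-flat, since flatness can be tested modulo the powers of $\varpi$ [Bos14, §7.3]. Let $S$ and $V$ be the generic fibers of $\operatorname{Spf}B$ and $\mathcal V$.

Each $\mathcal N_i$ defines compatible maps $\operatorname{Spec}\mathcal O_C/\varpi^n\to\mathcal C_n$. Their fiber products with $\operatorname{Spec}B_n$ are smooth over the henselian local rings $\mathcal O_C/\varpi^n$ and have nonempty special fiber. So they admit compatible sections. These give a map $B\to\mathcal O_C$ along which $\mathcal V$ pulls back to $\mathcal N_i$. $\square$

Propositions 4.2.3 and 4.3.1 together give:

**Theorem 4.3.2.** *For each $r$, there are an affinoid $S$ and an $S$-flat coherent sheaf $V$ on $X\times S$ that has every preperiodic vector bundle of rank $r$ with trivial determinant as a fiber.* $\square$

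## 5. Finiteness of covers

In this section, we deduce the results of §1.1 from Theorem 4.3.2.

### 5.1. Rigidity

We first recall cohomology and base change in the form that we need. For a finite $C$-algebra $\Lambda$, we write $X_\Lambda=X\times\operatorname{Sp}\Lambda$.

**Lemma 5.1.1.** *Let $X$ be proper, let $S=\operatorname{Sp}R$, and let $f\in R$. Let $W$ be a coherent sheaf on $X\times S$ that is $S$-flat over $\{f\ne0\}$. There is a bounded complex $P$ of finite projective $R[1/f]$-modules in degrees $\geq 0$, with compatible identifications*
$$\mathrm H^0(P)=\mathrm H^0(X\times S,W)[1/f],\qquad \mathrm H^j(P\otimes\Lambda)=\mathrm H^j(X_\Lambda,W_\Lambda)$$
*for all finite-dimensional quotients $\Lambda$ of $R[1/f]$.*

*Proof.* Take the Čech complex of $W$ for a finite affinoid cover of $X$, and invert $f$. Its terms are flat, and its cohomology is finite by Kiehl's theorem [Kie67]. Now apply [Mum70, §5, Lemmas 1 and 2]. $\square$

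**Proposition 5.1.2.** *Let $X$ be reduced, connected and proper. There are only finitely many isomorphism classes of vector bundles $E$ on $X$ of rank $r$ with $\det E\cong\mathcal O_X$ and $F^*E\cong E$.*

*Proof.* Suppose not. Take $S=\operatorname{Sp}R$ and $V$ from Theorem 4.3.2. Choose an infinite set $\Sigma\subset S(C)$ such that the $V_s$, $s\in\Sigma$, are pairwise nonisomorphic bundles of this kind. Replace $S$ by a reduced irreducible component of positive dimension of the Zariski closure of $\Sigma$. We may then assume that $R$ is a domain and that $\Sigma$ is Zariski dense.

*Step 1. Spreading out the Frobenius structure.*

The locus where $V$ is not locally free is Zariski closed in $X\times S$. By flatness, it misses $X\times\{s\}$ for $s\in\Sigma$. Its image in $S$ is Zariski closed by the proper mapping theorem [BGR84, Prop. 9.6.3/3]. So $V$ is locally free over $\{f\neq0\}$ for some nonzero $f\in R$.

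Apply Lemma 5.1.1 to $\mathcal Hom(F^*V,V)$, where $F$ is the absolute Frobenius of $X\times S$. After changing $f$, the cohomology modules of the resulting complex are free, so they commute with base change.

Pick $s\in\Sigma$ with $f(s)\neq0$. Let $\mathfrak n$ be its maximal ideal, and put $E=V_s$. Then an isomorphism $F^*E\to E$ lifts to an element $\varphi\in\operatorname{Hom}(F^*V,V)[1/f]$.

*Step 2. The family is constant to every order at $s$.*

Let $\Lambda=R/\mathfrak n^j$. By Nakayama's lemma, $\varphi$ induces an isomorphism $F^*V_\Lambda\cong V_\Lambda$. For $p^e\ge j$, the map $F^e\colon X_\Lambda\to X_\Lambda$ factors as $X_\Lambda\xrightarrow{h}X\hookrightarrow X_\Lambda$. Therefore
$$V_\Lambda\cong F^{e*}V_\Lambda\cong h^*E\cong F^{e*}(E\otimes_C\Lambda)\cong E\otimes_C\Lambda.$$
After composing with an automorphism of $E$, this isomorphism reduces to the identity.

*Step 3. End of proof.*

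Let $P$ be the complex of Lemma 5.1.1 for $\mathcal Hom(\mathrm{pr}_X^*E,V)$, with differential $\partial$. By Step 2, for every $j$ there is an $x\in P^0$ that lifts $\mathrm{id}_E$ and satisfies $\partial x\in\mathfrak n^jP^1$. For large $j$, Artin–Rees gives $\partial x\in\partial(\mathfrak nP^0)$. So $\mathrm{id}_E$ lifts to an element $u\in\operatorname{Hom}(\mathrm{pr}_X^*E,V)[1/f]$.

Fix $x_0\in X(C)$. The points $t\in\{f\ne0\}$ at which $u_t$ is invertible at $x_0$ form a Zariski open set containing $s$. This set contains some $t\in\Sigma\smallsetminus\{s\}$. Both $E$ and $V_t$ have trivial determinant, so $\det u_t$ is a nonzero element of $\mathrm H^0(X,\mathcal O_X)=C$. Hence $u_t\colon V_s\to V_t$ is an isomorphism, a contradiction. $\square$

### 5.2. The fundamental group

**Theorem 5.2.1.** *Let $X$ be a connected proper rigid-analytic space over $C$. Then $\pi_1^{\text{ét}}(X)$ has finitely many open subgroups of each index.*

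*Proof.* Nilpotents do not affect finite étale covers, so we may assume that $X$ is reduced. An open subgroup of index $n$ contains an open normal subgroup of index at most $n!$. So it suffices to treat open normal subgroups of bounded index.

Every group of order at most $n$ embeds into $\mathrm{SL}_{n+1}(\mathbf F_p)$. It is therefore enough to show, for fixed $r$, that the continuous homomorphisms $\rho\colon\pi_1^{\text{ét}}(X)\to\mathrm{SL}_r(\mathbf F_p)$ have only finitely many distinct kernels.

Given $\rho$, choose a connected Galois cover $X'\to X$ that trivializes it. Let $E_\rho$ be the descent of $\mathcal O_{X'}^r$ along $\rho$. The matrices $\rho(\gamma)$ have determinant $1$ and are fixed by Frobenius. Hence $\det E_\rho\cong\mathcal O_X$ and $F^*E_\rho\cong E_\rho$. By Proposition 5.1.2, the $E_\rho$ fall into finitely many isomorphism classes.

Suppose that $E_\rho\cong E_{\rho'}$, and choose one $X'$ that trivializes both representations. The space $X'$ is reduced, connected and proper. So the isomorphism pulls back to a matrix in $\mathrm{GL}_r(\mathcal O(X'))=\mathrm{GL}_r(C)$. This matrix conjugates $\rho$ into $\rho'$, and thus $\ker\rho=\ker\rho'$. $\square$

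### 5.3. Applications

Let $X$ be smooth, let $D=D_1+\dots+D_m$ be a strict normal crossings divisor, and put $U=X\smallsetminus D$. We say that a finite étale cover of $U$ is *tame along $D$* if it extends to a finite normal cover of $X$ that, over every affinoid open $\operatorname{Sp}A$, is tamely ramified at the generic points of $D$ in $\operatorname{Spec}A$. This puts no condition on the ramification along the special fiber of a model.

**Corollary 5.3.1.** *If $X$ is also connected and proper, then $U$ has only finitely many finite étale covers of degree $n$ that are tame along $D$.*

*Proof.* Let $N$ be the prime-to-$p$ part of $n!$. We construct a proper space over $X$ on which the divisors $D_j$ acquire $N$-th roots.

Let $P\to X$ be the $\mathbf G_m^m$-torsor of trivializations of the bundles $\mathcal O(D_j)$, and put $W_0=P/\varpi^{\mathbf Z^m}$. Locally on $X$, this is a product with a power of a Tate curve. So $W_0$ is smooth and proper.

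The pullback of $\mathcal O(D_j)$ to $W_0$ is the descent of $\mathcal O_P$ along a character $\mathbf Z^m\to C^\times$. This character has an $N$-th root, and hence so does the line bundle. Let $W\to W_0$ be the fiber product of the resulting cyclic covers of degree $N$ branched along the $D_j$. Then $W$ is smooth and proper. Replace it by a connected component, and let $W_U\subset W$ be the preimage of $U$.

The map $W_0\to X$ is a locally trivial fibration with connected fibers, and $W\to W_0$ is finite étale over $U$. So the image $\Gamma$ of $\pi_1^{\text{ét}}(W_U)\to\pi_1^{\text{ét}}(U)$ is open.

Consider a cover of degree $n$ that is tame along $D$. Its ramification indices divide $N$. By Abhyankar's lemma and purity of the branch locus [SGA1, X §3], its normalized pullback to $W$ is étale. So its monodromy on $\pi_1^{\text{ét}}(W_U)$ factors through $\pi_1^{\text{ét}}(W)$.

By Theorem 5.2.1, there are finitely many continuous homomorphisms $\pi_1^{\text{ét}}(W)\to\mathfrak S_n$. Hence a single open subgroup of $\Gamma$ acts trivially on all the covers in question. This subgroup is open in $\pi_1^{\text{ét}}(U)$, so there are finitely many such covers. $\square$

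**Corollary 5.3.2.** *Let $X$ be proper. Then $\sum_j\dim_\kappa \mathrm H^j(X_{\text{ét}},\mathbf L)$ is bounded as $\kappa$ ranges over the finite fields of characteristic $p$ and $\mathbf L$ over the $\kappa$-local systems of rank $r$.*

*Proof.* Embed $\kappa=\mathbf F_{p^a}$ into $C$, and let $E$ be the vector bundle $\mathbf L\otimes_\kappa\mathcal O_X$. On $X_{\text{ét}}$ we have the Artin–Schreier sequence
$$0\to\mathbf L\to E\xrightarrow{\,1-F^a\,}E\to0.$$
The étale cohomology of $E$ is its coherent cohomology [dJvdP96, §3.2], so it is finite-dimensional. For a $p^a$-linear operator $F^a$ on a finite-dimensional $C$-vector space $H$, the map $1-F^a$ is surjective, and its kernel has $\kappa$-dimension at most $\dim_CH$. Thus
$$\dim_\kappa \mathrm H^j(X_{\text{ét}},\mathbf L)\le\dim_C\mathrm H^j(X,E).$$

The bundle $E\oplus(\det E)^{-1}$ is preperiodic of rank $r+1$ with trivial determinant. So it is a fiber of the sheaf $V$ from Theorem 4.3.2. By Lemma 5.1.1 with $f=1$, the total dimension of the cohomology of these fibers is bounded. $\square$
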